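\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\rup}[1]{\lceil #1 \rceil}
\newcommand{\rdown}[1]{\lfloor #1 \rfloor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\ddiv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
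\newtheorem{cor}[thm]{Corollary}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\title[Effective $F$-regularity]{Effective $F$-regularity for log Fano pairs and klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 13A35, 14B05}
\keywords{Fano varieties, klt singularities, globally $F$-regular, test ideals}

\begin{document}

\begin{abstract}
Klt singularities are known to become strongly $F$-regular, and log Fano pairs globally $F$-regular, modulo all sufficiently large primes. We make both theorems effective in every dimension. A $d$-dimensional klt singularity in characteristic $p$ is strongly $F$-regular if a log resolution of its Nash ideal $\fn$ lifts modulo $p^2$ and $p>2d\cdot\max\{1,1/\lct(\fn)\}$. The constant $2$ is optimal. We prove this for pairs, deduce an explicit bound for the global $F$-regularity of singular log Fano pairs and weak Fano varieties, and obtain similar bounds for rational singularities and for test ideals.
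\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Our ground field $k$ is algebraically closed of characteristic $p>0$, unless we say otherwise. A globally $F$-regular variety satisfies many of the vanishing theorems that can fail in positive characteristic, so one would like to know for which $p$ a given Fano variety has this property. In arbitrary dimension, the basic result is asymptotic.

\begin{thm}[{\cite{Har98a}, \cite{MS97}, \cite{Tak04}, \cite{SS10}}]\label{thm:classical}
Let $(X,\Delta)$ be a klt pair in characteristic zero. For $p\gg0$, its reduction modulo $p$ is strongly $F$-regular. If $X$ is projective and $-(K_X+\Delta)$ is ample, then the reduction is globally $F$-regular for $p\gg 0$.
\end{thm}

The proofs discard two kinds of primes. The first are the primes at which a chosen log resolution has bad reduction, and these can be read off from the resolution. The second come from Serre vanishing for sheaves of differential forms on the resolution, and the proofs give no estimate for them. Primes of the second kind are really needed, as Fermat hypersurfaces show.

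Explicit bounds have been obtained for special classes. Optimal ones are due to Hara for surface singularities and smooth del Pezzo surfaces \cite{Har98b}, \cite[Example 5.5]{Har98a}, to Kawakami and Tanaka for canonical weak del Pezzo surfaces \cite{KT24}, and to Tanaka for smooth Fano threefolds \cite{Tan26}. These rest on classification. Bounds for certain graded isolated singularities appear in \cite{Fed93}, \cite{BS15} and \cite{Can16}.

In this paper we bound the primes of the second kind for all klt pairs. The bound is expressed through the \emph{Nash ideal}
\[
\fn_X\coloneqq \operatorname{Im}\bigl(\Omega_X^{\dim X}\otimes\cO_X(-K_X)\to\cO_X\bigr).
\]
It contains the Jacobian ideal $\Jac_X$, and equals it for local complete intersections. Good reduction is expressed by the existence of a \emph{liftable resolution}, that is, a log resolution which lifts to $W_2(k)$ together with its boundary (see Definition \ref{dfn:liftable} for the precise conditions).

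\begin{theo}\label{thm:global}
Let $(X,\Delta)$ be a projective klt pair of dimension $n\geq1$, and let $m$ be a positive integer such that $L\coloneqq-m(K_X+\Delta)$ is an ample Cartier divisor. Put $B\coloneqq\Supp\Delta$ and $\fu\coloneqq\fn_X\cdot\cO_X(-B)$. Choose integers $h,a,b$ such that $hL$ is very ample and both $\cO_X(aL-K_X)$ and $\cO_X(bL-B)$ are globally generated. Put $\ell\coloneqq(n+1)h+a+b$. If $(X,\fu)$ has a liftable resolution and
\[
p>2(n+1)\cdot\max\Bigl\{m\ell,\ \frac1{\lct(X,\Delta;\fu)}\Bigr\},
\]
then $(X,\Delta)$ is globally $F$-regular.
\end{theo}

For the higher-dimensional counterparts of the surfaces in \cite{KT24}, the bound can be written in terms of the $\alpha$-invariant.

\begin{cor}\label{cor:weak}
Let $X$ be a Gorenstein canonical Fano variety of dimension $n$ with $-hK_X$ very ample. Assume that $(X,\fn_X)$ has a liftable resolution and that
\[
p>\frac{2h(n+1)^2}{\min\{1,\alpha(X)\}}.
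\]
Then $X$ is globally $F$-regular. So is every weak Fano variety that has a crepant birational morphism to $X$.
\end{cor}

\begin{rem}\label{rem:reduction}
Suppose that we start from a pair over a number field and a log resolution of $\fu$ obtained by blowing up smooth centres. At an unramified prime where these data have good reduction, we get a liftable resolution, and the log canonical threshold is the one computed in characteristic zero. For example, a K-semistable Gorenstein Fano variety has $\alpha\geq 1/(n+1)$ \cite{FO18}. It is therefore globally $F$-regular at every unramified prime $p>2h(n+1)^3$ at which the resolution and the embedding by $-hK_X$ have good reduction.
\end{rem}

\begin{rem}
No bound depending only on $n$ holds for all klt Fano varieties, even for $n=2$ \cite{CTW18}. When $X$ is smooth and $-K_X$ is very ample, Theorem \ref{thm:global} asks for $p>2n(n+1)$, and this quadratic order cannot be lowered (Example \ref{ex:fermat}). In low dimension our numbers are weaker than those of \cite{KT24} and \cite{Tan26}. We do not know whether the lifting hypothesis can be dropped.
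\end{rem}

Theorem \ref{thm:global} comes from the following local statement, applied to the cone over $X$. It allows singularities that are not isolated, not graded and not complete intersections, and it puts no condition on the Cartier index.

\begin{theo}\label{thm:local}
Let $(X,\Delta)$ be a klt pair of dimension $d$, let $B$ be a reduced divisor containing $\Supp\Delta$, and let $\fu\subset\fn_X\cdot\cO_X(-B)$ be a nonzero ideal. If $(X,\fu)$ has a liftable resolution and
\[
p>2d\cdot\max\Bigl\{1,\ \frac1{\lct(X,\Delta;\fu)}\Bigr\},
\]
then $(X,\Delta)$ is strongly $F$-regular.
\end{theo}

\begin{rem}
The constant $2$ is optimal. For example, the singularity $w^2=x_1^{d+2}+\dots+x_d^{d+2}$, with $d\geq4$ even, is covered by Theorem \ref{thm:local} for $p>2d+8+16/(d-2)$, and it is not $F$-pure if $p=2d+3$ (Example \ref{ex:double}). The linear dependence on $1/\lct$ is also needed, already for $d=3$ (Example \ref{ex:cubic}).
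\end{rem}

Here is the idea of the proof, for $X$ Gorenstein and $\Delta=0$. Let $\xi$ generate the socle of $H^d_x(\cO_X)$. As $p$-th powers are closed, $\xi^p$ defines a class in the local cohomology of a de Rham complex. We follow this class while allowing the forms to acquire poles along $\fu$.
\begin{enumerate}
\item[(i)] On the resolution, the class survives poles of order less than $p\cdot\min\{1,\lct(\fu)\}$. This uses the theorem of Deligne and Illusie \cite{DI87}, in the manner of \cite{Har98a} and \cite{MS97}.
\item[(ii)] On $X$ itself, if $\xi^p$ vanishes in $H^d_x(\cO_X)$, then the class is built from lower local cohomology of differential forms. The Nash ideal annihilates these modules, and as a result the class dies after poles of order $2d$.
\end{enumerate}
Step (ii) takes the place of Serre vanishing. It draws on two older ideas: the use of derivations to bound $p$, as in \cite{Fed93} and \cite{BS15}, and the role of Jacobian elements as uniform annihilators in tight closure theory (see \cite{HH02}). To give a meaning to poles along an ideal, we pass to the universal linear combination of its generators on $X\times\P^r$.

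The same argument gives effective forms of two more comparison theorems: that rational singularities have $F$-rational type \cite{Har98a}, \cite{MS97}, and that the multiplier ideal reduces to the test ideal \cite{Smi00}, \cite{Har01}.

\begin{theo}\label{thm:test}
Let $X$ be a normal quasi-projective variety of dimension $d$, and assume $p>2d$.
\begin{enumerate}
\item Suppose that $X$ is Cohen--Macaulay and that $(X,\fn_X)$ has a liftable resolution. If $\cJ(\omega_X,\fn_X^{2d/p})=\omega_X$, then $X$ is $F$-rational.
\item Suppose that $K_X$ is $\Q$-Cartier and that $(X,\Jac_X)$ has a liftable resolution. Then
\[
\cJ\bigl(X,\Jac_X^{4d/p}\bigr)\subset\tau(X)\subset\cJ(X).
\]
In particular, $\tau(X)=\cJ(X)$ once $4d/p$ is smaller than the first positive jumping number of $\Jac_X$.
\end{enumerate}
\end{theo}

\section{Preliminaries}

\subsection{Notation and terminology}

\begin{enumerate}
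\item Varieties are integral and quasi-projective over $k$. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. For singularities of pairs we follow \cite{Kol13}. For a birational morphism $\pi\colon Y\to X$ we choose canonical divisors with $\pi_*K_Y=K_X$.
\item For a $\Z$-divisor $G$ on a normal variety $X$, we write $\Omega_X^{[j]}(G)$ for the reflexive hull of $\Omega^j_X\otimes\cO_X(G)$. We always view it as a sheaf of rational $j$-forms.
\item For a complex $\cK^\bullet$ of abelian sheaves, $\HH^i_Z(\cK^\bullet)$ is hypercohomology with supports in a closed set $Z$, and $\cK^{\geq j}$ is the subcomplex of terms in degrees at least $j$.
\item For a klt Fano variety $X$, the number $\alpha(X)$ is the infimum of $\lct(X;D)$ over all effective $D\sim_\Q-K_X$.
\end{enumerate}

\subsubsection{Liftable resolutions}

\begin{dfn}\label{dfn:liftable}
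Let $X$ be a normal variety and $\fu\subset\cO_X$ a nonzero ideal. A \emph{liftable resolution} of $(X,\fu)$ is a projective birational morphism $\pi\colon Y\to X$ from a smooth variety, together with a reduced simple normal crossing divisor $E$ on $Y$, such that:
\begin{enumerate}
\item $E$ contains the exceptional locus, and $\fu\cO_Y=\cO_Y(-M)$ for a divisor $M$ supported on $E$;
\item $E$ supports an effective divisor $A$ such that $-A$ is $\pi$-ample;
\item $(Y,E)$ lifts to a smooth $W_2(k)$-scheme with a relative simple normal crossing divisor.
\end{enumerate}
\end{dfn}

We keep the letters $\pi,Y,E,M,A$ for these data. Condition (2) holds whenever $\pi$ is a sequence of blowups whose exceptional divisors pull back into $E$. Neither $X$ nor $\pi$ is required to lift. Liftable resolutions restrict to open subsets of $X$.

Let $(X,\Delta)$ be a pair with $\pi^{-1}(\Supp\Delta)\subset E$, and let $t\geq0$. The multiplier ideal and the multiplier module are
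\begin{align*}
\cJ(X,\Delta,\fu^t)&=\pi_*\cO_Y\bigl(K_Y-\rdown{\pi^*(K_X+\Delta)+tM}\bigr),\\
\cJ(\omega_X,\fu^t)&=\pi_*\cO_Y\bigl(K_Y-\rdown{tM}\bigr).
\end{align*}
The second formula makes sense for any normal $X$. If $(X,\Delta)$ is klt, then $t<\lct(X,\Delta;\fu)$ is equivalent to $\rdown{\pi^*(K_X+\Delta)+tM}\leq K_Y$.

\subsubsection{The Nash ideal}

Let $X=\Spec R$ be normal of dimension $d$. The ideal $\fn_X$ is generated by the nonzero elements of the form $c=\varphi(dx_1\wedge\dots\wedge dx_d)$, where $x_1,\dots,x_d\in R$ and $\varphi\in\Hom(\omega_X,\cO_X)$. We write $dx\coloneqq dx_1\wedge\dots\wedge dx_d$, and $dx_I$ for the partial wedge products.

\begin{lem}\label{lem:nash}
With this notation, the following hold.
\begin{enumerate}
\item For every $\Z$-divisor $G$ and every $j\geq0$,
\[
c\cdot\Omega_X^{[j]}(G)\subset\bigoplus_{|I|=j}\cO_X(G)\,dx_I\subset\Omega_X^{[j]}(G).
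\]
\item $X$ is regular outside the zero locus of $\fn_X$.
\item $\Jac_X\subset\fn_X$. If $K_X$ is $\Q$-Cartier and $X$ has a log resolution, then $\fn_X\subset\cJ(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $dx\neq0$, a local section of $\Omega^{[j]}_X(G)$ can be written as $\eta=\sum f_I\,dx_I$ with $f_I\in k(X)$. Wedging with the complementary differentials shows that $f_I\,dx$ is a section of $\Omega^{[d]}_X(G)$. Applying $\varphi$ gives $cf_I\in\cO_X(G)$. The second inclusion is clear.

(2) We may assume that some $c$ is a unit. By (1), the derivations $\partial/\partial x_i$ preserve $R$. The monomials $x^\nu$ with $0\leq\nu_i<p$ form a basis of $k(X)$ over $k(X)^p$, and the coefficients in this basis are extracted by polynomials in the operators $x_i$ and $\partial/\partial x_i$. By normality $R\cap k(X)^p=R^p$. Hence $R$ is free over $R^p$, and it is regular by Kunz's theorem.

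(3) Embed $X$ in $\mathbb A^N$. Let $c'\neq0$ be a minor of size $N-d$ of the Jacobian matrix, and let $x_1,\dots,x_d$ be the coordinates that it omits. Then $c'$ lies in the zeroth Fitting ideal of $\Omega^1_X/\sum\cO_X\,dx_i$. So $dx\neq0$, and on the smooth locus this Fitting ideal defines $\ddiv(dx)$. By normality, $dx\mapsto c'$ defines a homomorphism $\omega_X\to\cO_X$, and thus $c'\in\fn_X$.

For the last assertion, take $K_X=\ddiv_X(dx)$ and $K_Y=\ddiv_Y(dx)\geq0$ on a log resolution $\pi\colon Y\to X$. Since $\ddiv_X(c)\geq K_X$, we get $\ddiv_Y(c)+K_Y-\pi^*K_X\geq0$.
\end{proof}

\subsection{\texorpdfstring{$F$}{F}-regularity and test ideals}

A pair $(X,\Delta)$ is \emph{globally $F$-regular} if for each effective divisor $D$ the map $\cO_X\to F^e_*\cO_X(\rup{(p^e-1)\Delta}+D)$ splits for some $e>0$. It is \emph{strongly $F$-regular} if this holds on the members of an open cover.

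\begin{prop}[{\cite[Theorem 3.9, Proposition 5.3]{SS10}}]\label{prop:SS}
Let $(X,\Delta)$ be a pair.
\begin{enumerate}
\item Suppose that $D$ is an effective divisor such that $(X,\Delta)$ is globally $F$-regular on $X\setminus D$ and $\cO_X\to F_*\cO_X(\rup{(p-1)\Delta}+D)$ splits. Then $(X,\Delta)$ is globally $F$-regular.
\item Suppose that $X$ is projective and $L$ is an ample Cartier divisor. Let $C=\Spec\bigoplus_{i\geq0}H^0(X,iL)$ and let $\Delta_C$ be the cone over $\Delta$. If $(C,\Delta_C)$ is strongly $F$-regular, then $(X,\Delta)$ is globally $F$-regular.
\end{enumerate}
\end{prop}

Let $x$ be a closed point of a normal $d$-dimensional variety $X$. The module $H^d_x(\cO_X(K_X))$ is the injective hull of the residue field. By local duality, for an effective divisor $D$, the map $\cO_X\to F_*\cO_X(D)$ splits near $x$ if and only if the $p$-th power of a generator of its socle is nonzero in $H^d_x(\cO_X(pK_X+D))$.

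For Theorem \ref{thm:test} we also need the following standard facts about the tight closure $0^*$ of the zero submodule; see \cite{ST12} for a survey.
\begin{enumerate}
\item[(T1)] If $X$ is Cohen--Macaulay, it is $F$-rational at $x$ if and only if $0^*=0$ in $H^d_x(\cO_X)$. The submodule $0^*\subset H^d_x(\cO_X)$ is stable under Frobenius. It is annihilated by a power of any ideal that vanishes on the singular locus.
\item[(T2)] If $K_X$ is $\Q$-Cartier, the stalk at $x$ of the test ideal $\tau(X)$ is the annihilator of $0^*\subset H^d_x(\cO_X(K_X))$, and $\tau(X)\subset\cJ(X)$. For $\xi\in0^*$ and $v\in\tau(X)$, we have $v\xi^p=0$ in $H^d_x(\cO_X(pK_X))$. Moreover $\Jac_X\subset\tau(X)$ \cite[Theorem 3.4]{HH02}.
\end{enumerate}

\subsection{Logarithmic de Rham complexes}

\begin{thm}\label{thm:DI}
Let $Y$ be a smooth variety of dimension $d$ and $E$ a reduced simple normal crossing divisor on it.
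\begin{enumerate}
\item \textup{\cite[Lemma 3.3]{Har98a}} For $\Z$-divisors $N$ and $N'$ with $0\leq N'\leq(p-1)E$, the inclusion
\[
\Omega^\bullet_Y(\log E)(pN)\subset\Omega^\bullet_Y(\log E)(pN+N')
\]
is a quasi-isomorphism.
\item \textup{\cite[4.2]{DI87}} If $p>d$ and $(Y,E)$ lifts to $W_2(k)$, then $\cO_Y\to F_*\Omega^\bullet_Y(\log E)$ has a left inverse in the derived category of $\cO_Y$-modules.
\item \textup{\cite[Corollary 3.8]{Har98a}} Under the hypotheses of (2), suppose that $Y$ is projective over an affine variety. If $\Theta$ is an ample $\Q$-divisor whose fractional part is supported on $E$, then $H^i(Y,\cO_Y(K_Y+\rup\Theta))=0$ for $i>0$.
\end{enumerate}
\end{thm}

The next lemma adds poles along a family of hyperplanes. That family is not assumed to lift, and its dimension may exceed $p$.

\begin{lem}\label{lem:injective}
Let $(Y,E)$ be as in Theorem \ref{thm:DI}(2), and let $\Theta$ be a $\Q$-divisor whose fractional part is supported on $E$. Put $P=\P^r$, and let $q\colon Y\times P\to Y$ be the projection. Let $H\subset Y\times P$ be an effective divisor that restricts to a hyperplane on every fibre of $q$. For an integer $0\leq s<p$, put
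\[
\cL^\bullet\coloneqq\Omega^\bullet_{Y\times P}\bigl(\log(q^*E+H)\bigr)\bigl(q^*\rdown{p\Theta}+sH\bigr).
\]
Then, for every closed set $Z\subset Y$ and every $i$, the map $f\mapsto q^*f^p$ induces an injection
\[
H^i_Z(\cO_Y(\rdown\Theta))\hookrightarrow\HH^i_{Z\times P}(\cL^\bullet).
\]
\end{lem}

\begin{proof}
The divisor $H$ is smooth over $Y$, so $q^*E+H$ is simple normal crossing. With $N=\rdown\Theta$, the map is induced by the composite
\[
\cO_Y(N)\to\Omega^\bullet_Y(\log E)(pN)\to Rq_*\Omega^\bullet_{Y\times P}(\log(q^*E+H))(pq^*N)\to Rq_*\cL^\bullet.
\]
The first arrow has a left inverse, by Theorem \ref{thm:DI}(2) tensored with $\cO_Y(N)$. The third is an isomorphism by Theorem \ref{thm:DI}(1).

The second is an isomorphism term by term. Indeed, $\Omega^j_{Y\times P}(\log(q^*E+H))$ has a filtration with quotients $q^*\Omega_Y^{j-l}(\log E)\otimes\Omega^l_{Y\times P/Y}(\log H)$. On a fibre of $q$, the second factor is a direct sum of copies of $\cO_P(-l)$, which has no cohomology for $1\leq l\leq r$.
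\end{proof}

\section{Proofs of main theorems}

\subsection{Annihilators of local cohomology}

The sheaf $\cO_X(\rdown\Gamma)$ of a $\Q$-Cartier $\Q$-divisor $\Gamma$ need not be Cohen--Macaulay. We bound its lower local cohomology independently of $\Gamma$.

\begin{lem}\label{lem:annihilate}
Let $X$ be a normal affine variety of dimension $d<p$, $x\in X$ a closed point, and $B$ a reduced divisor. Let $\pi\colon Y\to X$ be a liftable resolution of $(X,\fu)$ for an ideal $\fu\subset\cO_X(-B)$. Let $\Gamma$ be a $\Q$-Cartier $\Q$-divisor whose fractional part is supported on $B$.
\begin{enumerate}
\item $R^i\pi_*\cO_Y(K_Y+\rup{\pi^*\Gamma})=0$ for $i>0$.
\item If $(X,\Delta)$ is a pair with $\Supp\Delta\subset B$, then $\cO_X(-B)\cdot\cJ(X,\Delta)$ annihilates $H^i_x(\cO_X(\rdown\Gamma))$ for $i<d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For small rational $\epsilon>0$, the $\Q$-divisor $\pi^*\Gamma-\epsilon A$ is ample, its fractional part is supported on $E$, and its round-up is $\rup{\pi^*\Gamma}$. So Theorem \ref{thm:DI}(3) applies.

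(2) By (1) for $-\Gamma$, together with Grothendieck duality and local duality,
\[
\HH^i_x\bigl(R\pi_*\cO_Y(\rdown{\pi^*\Gamma})\bigr)=0\qquad(i<d).
\]
Let $b_1\in\cO_X(-B)$ and $b_2\in\cJ(X,\Delta)$, and put $N=K_Y+\rup{\pi^*(\Gamma-K_X-\Delta)}$. The inequality $\rup{y-z}\geq\rdown y-\rdown z$ for real numbers gives $b_2\cdot\cO_Y(\rdown{\pi^*\Gamma})\subset\cO_Y(N)$. By (1),
\[
R\pi_*\cO_Y(N)=\pi_*\cO_Y(N)\subset\cO_X(\rup{\Gamma-\Delta})\subset\cO_X(\rdown\Gamma+B).
\]
Hence multiplication by $b_1b_2$ factors as
\[
\cO_X(\rdown\Gamma)\to R\pi_*\cO_Y(\rdown{\pi^*\Gamma})\xrightarrow{b_2}\pi_*\cO_Y(N)\xrightarrow{b_1}\cO_X(\rdown\Gamma),
\]
and it is zero on $H^i_x$ for $i<d$.
\end{proof}

\subsection{A criterion for the non-vanishing of \texorpdfstring{$p$}{p}-th powers}

All three theorems rest on the following proposition.

\begin{prop}\label{prop:key}
Let $X$ be a normal affine variety of dimension $d\geq2$, with $p>2d$. Let $x\in X$ be a closed point, $B$ a reduced divisor, and $\Gamma$ a $\Q$-Cartier $\Q$-divisor whose fractional part is supported on $B$. Let $\fb\subset\cO_X(-B)$ be an ideal that annihilates $H^i_x(\cO_X(\rdown{p\Gamma}))$ for all $i<d$. Let $\fu\subset\fn_X\cdot\fb$ be a nonzero ideal and $\pi\colon Y\to X$ a liftable resolution of $(X,\fu)$. Put
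\[
Z\coloneqq\pi^{-1}(x),\qquad\Theta\coloneqq\pi^*\Gamma+\frac{2d}{p}M.
\]
Suppose that $\xi\in H^d_x(\cO_X(\rdown\Gamma))$ has nonzero image in $H^d_Z(\cO_Y(\rdown\Theta))$. Then there is $v\in\fu$ such that $v^2\xi^p\neq0$ in $H^d_x(\cO_X(\rdown{p\Gamma}))$.
\end{prop}

\begin{proof}
We assume that $v^2\xi^p=0$ for all $v\in\fu$, and show that $\xi$ maps to zero in $H^d_Z(\cO_Y(\rdown\Theta))$.

Put $G=\rdown{p\Gamma}$. Choose generators $u_0,\dots,u_r$ of $\fu$, and let $P=\P^r$ have coordinates $t_0,\dots,t_r$. Let $D\subset X\times P$ be the Cartier divisor defined by
\[
u\coloneqq u_0t_0+\dots+u_rt_r\in H^0\bigl(X\times P,\cO_X\boxtimes\cO_P(1)\bigr).
\]
Since $\fu\subset\cO_X(-B)$, we have $D\geq B\times P$. Put $W=\{x\}\times P$, which has codimension $d$.

\medskip
\textbf{Step 1: Complexes with bounded poles.}
For $a\geq0$ define
\[
\cM^j_a\coloneqq\Omega^{[j]}_{X\times P}(G\times P+aD),\qquad
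\cK^j_a\coloneqq\{\eta\in\cM^j_a\mid d\eta\in\cM_a^{j+1}\}.
\]
Then $\cK^\bullet_a$ is a complex of abelian sheaves, and it increases with $a$. Outside $\Supp D$, every coefficient of $G\times P+aD$ is divisible by $p$, so the exterior derivative preserves the permitted pole order there. Along a component of $D$ it raises the pole order by at most one. Therefore
\begin{equation}\label{eq:sandwich}
\cK^j_a\subset\cM^j_a\subset\cK^j_{a+1}.
\end{equation}
Membership of a rational form in $\cK^j_a$ is tested at points of codimension one. As $W$ has codimension at least two, sections extend uniquely across $W$, and
\begin{equation}\label{eq:depth}
H^0_W(\cK^j_a)=H^1_W(\cK^j_a)=0.
\end{equation}

\medskip
\textbf{Step 2: For $a\geq1$ and $i<d$, the map $H^i_W(\cK^j_a)\to H^i_W(\cK^j_{a+2})$ is zero.}
By \eqref{eq:sandwich}, it is enough to prove this for $\cM^j_a\subset\cM^j_{a+1}$. Multiplication by $u^a$ identifies
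\[
\cM^j_a\simeq\bigoplus_{l}\Omega^{[l]}_X(G)\boxtimes\Omega_P^{j-l}(a),
\]
and the inclusion $\cM^j_a\subset\cM^j_{a+1}$ becomes multiplication by $u$. Since $a\geq1$, the sheaves $\Omega^{j-l}_P(a)$ have no higher cohomology. The K\"unneth formula gives, for all $i$,
\begin{equation}\label{eq:kunneth}
H^i_W(\cM^j_a)\simeq\bigoplus_lH^i_x\bigl(\Omega^{[l]}_X(G)\bigr)\otimes_kH^0\bigl(P,\Omega_P^{j-l}(a)\bigr).
\end{equation}
By Lemma \ref{lem:nash}(1), multiplication on $\Omega_X^{[l]}(G)$ by a generator $c$ of $\fn_X$ factors through a direct sum of copies of $\cO_X(G)$. So $\fn_X\cdot\fb$ annihilates $H^i_x(\Omega^{[l]}_X(G))$ for $i<d$. This ideal contains $u_0,\dots,u_r$, and hence multiplication by $u$ is zero on \eqref{eq:kunneth}.

\medskip
\textbf{Step 3: The class of $\xi^p$ dies in $\cK^\bullet_{2d-1}$.}
For a local section $f$ of $\cO_X(\rdown\Gamma)$, the pullback of $f^p$ is a closed section of $\cK^0_0$. So $\xi$ determines compatible classes
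\[
\gamma_a\in\HH^d_W(\cK^\bullet_a)\qquad(a\geq0).
\]
We claim that for $1\leq j\leq d-1$, the class $\gamma_{2j+1}$ comes from $\HH^d_W(\cK_{2j+1}^{\geq j})$.

Under \eqref{eq:kunneth}, the image of $\gamma_2$ in $H^d_W(\cM^0_2)$ is $u^2\xi^p$. This is a quadratic form in $t_0,\dots,t_r$ with coefficients in $H^d_x(\cO_X(G))$. By assumption it vanishes at every point of $k^{r+1}$, so it is zero. Since $\cM^0_2\subset\cK_3^0$, the class $\gamma_3$ maps to zero in $H^d_W(\cK^0_3)$. This proves the claim for $j=1$.

Suppose that $\gamma'\in\HH^d_W(\cK_{2j+1}^{\geq j})$ lifts $\gamma_{2j+1}$, where $j\geq1$. The exact sequences
\[
\HH^d_W(\cK_a^{\geq j+1})\to\HH^d_W(\cK_a^{\geq j})\to H_W^{d-j}(\cK_a^j)
\]
are compatible with increasing $a$. By Step 2, the image of $\gamma'$ in $H^{d-j}_W(\cK^j_{2j+3})$ is zero. Thus $\gamma_{2j+3}$ comes from $\HH^d_W(\cK^{\geq j+1}_{2j+3})$, and the claim follows by induction.

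Only $H^1_W(\cK^{d-1}_{2d-1})$ and $H^0_W(\cK^d_{2d-1})$ contribute to $\HH^d_W(\cK_{2d-1}^{\geq d-1})$. Both vanish by \eqref{eq:depth}. The claim for $j=d-1$ now gives $\gamma_{2d-1}=0$.

\medskip
\textbf{Step 4: Passage to the resolution.}
Let $\Pi=\pi\times\mathrm{id}_P$, and let $q\colon Y\times P\to Y$ be the projection. The functions $u_i$ generate $\cO_Y(-M)$. Hence $\Pi^*D=q^*M+H$, where $H$ restricts to a hyperplane on every fibre of $q$. Let $\cL^\bullet$ be the complex of Lemma \ref{lem:injective} for $\Theta$ and $s=2d<p$. Its twisting divisor is
\[
q^*\rdown{p\Theta}+2dH=q^*\rdown{p\pi^*\Gamma}+2d\,\Pi^*D.
\]
A section of $\cO_X(G)$ pulls back to a section of $\cO_Y(\rdown{p\pi^*\Gamma})$, and the forms $dx_I$ of Lemma \ref{lem:nash} pull back to regular forms. So by Lemma \ref{lem:nash}(1), the sections of $u_i\cdot\Omega^{[l]}_X(G)$ pull back into $\Omega_Y^l(\rdown{p\pi^*\Gamma})$. Writing $u^{-(2d-1)}=u^{-2d}\cdot u$ on the affine charts of $P$, we obtain $\cM^j_{2d-1}\subset\Pi_*\cL^j$. This gives an inclusion of complexes $\cK^\bullet_{2d-1}\subset\Pi_*\cL^\bullet$ and a commutative square
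\[
\begin{array}{ccc}
H^d_x(\cO_X(\rdown\Gamma))&\longrightarrow&\HH^d_W(\cK^\bullet_{2d-1})\\[3pt]
\big\downarrow&&\big\downarrow\\[3pt]
H^d_Z(\cO_Y(\rdown\Theta))&\longrightarrow&\HH^d_{Z\times P}(\cL^\bullet),
\end{array}
\]
whose horizontal arrows are induced by $f\mapsto f^p$. The top arrow kills $\xi$ by Step 3, and the bottom arrow is injective by Lemma \ref{lem:injective}. So the left arrow kills $\xi$.
\end{proof}

\subsection{Strong \texorpdfstring{$F$}{F}-regularity: Proofs of Theorems \ref{thm:local} and \ref{thm:test}}

Both statements are local, and they are clear for $d\leq1$. We therefore assume that $X$ is affine with $d\geq2$, and we fix a closed point $x$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $\Gamma=K_X+\Delta$ and $\fb=\cO_X(-B)$. As the pair is klt, we have $\rdown\Gamma=K_X$ and $\cJ(X,\Delta)=\cO_X$. Lemma \ref{lem:annihilate}(2), applied to $p\Gamma$, shows that $\fb$ satisfies the hypothesis of Proposition \ref{prop:key}.

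Since $2d/p<\lct(X,\Delta;\fu)$, we have $\rdown\Theta\leq K_Y$. By Lemma \ref{lem:annihilate}(1), the identity of $\cO_X(K_X)$ factors as
\[
\cO_X(K_X)\to R\pi_*\cO_Y(\rdown\Theta)\to R\pi_*\cO_Y(K_Y)=\pi_*\cO_Y(K_Y)\subset\cO_X(K_X).
\]
Hence $H^d_x(\cO_X(K_X))\to H^d_Z(\cO_Y(\rdown\Theta))$ is injective. Let $\xi$ generate the socle of $H^d_x(\cO_X(K_X))$. Proposition \ref{prop:key} gives $v\in\fu$ such that $\xi^p$ is nonzero in
\[
H^d_x\bigl(\cO_X(pK_X+\rdown{p\Delta}+2\ddiv(v))\bigr).
\]
After shrinking $X$ around $x$, the map $\cO_X\to F_*\cO_X(\rdown{p\Delta}+2\ddiv(v))$ splits. Since $\ddiv(v)\geq B$, we have
\[
\rdown{p\Delta}+2\ddiv(v)\geq\rup{(p-1)\Delta}+\ddiv(v).
\]
The affine open set $\{v\neq0\}$ does not meet $\Delta$, and it is regular by Lemma \ref{lem:nash}(2). It is thus globally $F$-regular, and Proposition \ref{prop:SS}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:test}]
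(1) Apply Proposition \ref{prop:key} with $\Gamma=0$, $B=0$, $\fb=\cO_X$ and $\fu=\fn_X$. This is allowed because $X$ is Cohen--Macaulay. The map $H^d_x(\cO_X)\to H^d_Z(\cO_Y(\rdown\Theta))$ is Matlis dual to the inclusion $\cJ(\omega_X,\fn_X^{2d/p})\subset\omega_X$, so it is injective.

Starting from any $\xi_0\neq0$ in $H^d_x(\cO_X)$, we can therefore choose $v_e\in\fn_X$ inductively so that $\xi_{e+1}\coloneqq v_e^2\xi_e^p\neq0$. Note that $\xi_e\in\fn_X^{2e}\cdot\xi_0^{p^e}$. If $\xi_0$ were in $0^*$, then (T1) and Lemma \ref{lem:nash}(2) would give $\xi_e=0$ for large $e$. Hence $0^*=0$, and $X$ is $F$-rational at $x$.

(2) Apply Proposition \ref{prop:key} with $\Gamma=K_X$, $B=0$, $\fb=\Jac_X$ and $\fu=\Jac_X^2$. The hypotheses hold by Lemma \ref{lem:nash}(3) and Lemma \ref{lem:annihilate}(2). By (T2), every $\xi\in0^*\subset H^d_x(\cO_X(K_X))$ satisfies $v^2\xi^p=0$ for all $v\in\fu$. So $0^*$ lies in the kernel of
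\[
H^d_x(\cO_X(K_X))\to H^d_Z(\cO_Y(\rdown\Theta)).
\]
This map is Matlis dual to the inclusion in $\cO_X$ of the ideal
\[
\pi_*\cO_Y(K_Y-\rdown\Theta)=\cJ\bigl(X,\Jac_X^{4d/p}\bigr).
\]
That ideal therefore annihilates $0^*$, so it lies in $\tau(X)$ at $x$. The other inclusion is part of (T2).
\end{proof}

On a smooth variety, the $F$-pure threshold of a reduction is within $O(1/p)$ of the log canonical threshold for $p\gg0$ \cite{MZ13}. Theorem \ref{thm:local} gives an explicit estimate on any klt variety. Here $\fpt(X;f)$ is the supremum of those $t$ for which $(X,t\ddiv(f))$ is strongly $F$-regular.

\begin{cor}
Let $X$ be an affine klt variety of dimension $d$, and let $f$ be a nonzero function that is not a unit. Put $\lambda=\lct(X;f)$ and $\mu=\lct(X;\fn_X)$. If $(X,f\cdot\fn_X)$ has a liftable resolution and $p>2d\cdot\max\{1,1/\mu\}$, then
\[
\fpt(X;f)\geq\lambda-\frac{2d}{p}\Bigl(1+\frac\lambda\mu\Bigr).
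\]
\end{cor}

\begin{proof}
The same resolution is a liftable resolution of $(X,\fn_X)$, so $X$ is strongly $F$-regular by Theorem \ref{thm:local}. Let $t>0$ be a rational number smaller than the right-hand side. Then $(t+2d/p)/\lambda+2d/(p\mu)<1$. Comparing coefficients on $Y$ gives $2d/p<\lct(X,t\ddiv(f);f\cdot\fn_X)$. Now apply Theorem \ref{thm:local} with $B=\Supp\ddiv(f)$ and $\fu=f\cdot\fn_X$.
\end{proof}

\subsection{Global \texorpdfstring{$F$}{F}-regularity: Proof of Theorem \ref{thm:global}}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The divisor $(a+b)L-K_X-B$ has a nonzero section, and $B\geq\Delta$. So $(a+b+1/m)L$ is $\Q$-linearly equivalent to an effective $\Q$-divisor, which forces $a+b\geq-1$. It follows that $\ell\geq h\geq1$. In particular $p>2(n+1)$ and $p\nmid h$.

Let $R=\bigoplus_{i\geq0}H^0(X,iL)$ and $C=\Spec R$. Let $\Delta_C$ and $B_C$ be the cones over $\Delta$ and $B$. Then $C$ is normal of dimension $n+1$, and $m(K_C+\Delta_C)\sim0$. We shall apply Theorem \ref{thm:local} to $(C,\Delta_C)$.

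\medskip
\textbf{The ideal.}
The punctured cone is a $\mathbb G_m$-torsor over $X$. If $z$ is a local fibre coordinate of degree one, then wedging with $dz/z$ identifies $\omega_R$ with $\bigoplus_{i\in\Z}H^0(X,K_X+iL)$. Thus each $\varphi\in H^0(X,aL-K_X)$ defines a homomorphism $\omega_R\to R$ of degree $a$. Let $V\subset R_\ell$ be spanned by the elements
\[
g\cdot\varphi(ds_0\wedge\dots\wedge ds_n),\qquad s_i\in R_h,\quad\varphi\in H^0(X,aL-K_X),\quad g\in H^0(X,bL-B).
\]
By construction, $\fu_C\coloneqq VR$ lies in $\fn_C\cdot\cO_C(-B_C)$. Where $s_0\neq0$, we have
\[
ds_0\wedge\dots\wedge ds_n=h\,s_0^{n+1}\,\frac{dz}{z}\wedge d\Bigl(\frac{s_1}{s_0}\Bigr)\wedge\dots\wedge d\Bigl(\frac{s_n}{s_0}\Bigr).
\]
Since $hL$ is very ample, the forms $d(s/s_0)$ with $s\in R_h$ generate $\Omega_X^1$ there. As $p\nmid h$, the choice of $a$ and $b$ shows that $V$ generates the subsheaf $\fu\otimes\cO_X(\ell L)$ of $\cO_X(\ell L)$.

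\medskip
\textbf{The resolution.}
Let $\pi\colon Y\to X$ be a liftable resolution of $(X,\fu)$, and write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. Consider the line bundle
\[
\rho\colon Y_C\coloneqq\Spec_Y\bigoplus_{i\geq0}\cO_Y(i\pi^*L)\to Y,
\]
with zero section $E_0$. The natural map $\pi_C\colon Y_C\to C$ is projective and birational. Its exceptional locus lies in the simple normal crossing divisor $E_C\coloneqq E_0+\rho^*E$. We check the conditions of Definition \ref{dfn:liftable}.
\begin{enumerate}
\item By the description of $V$, we have $\fu_C\cO_{Y_C}=\cO_{Y_C}(-\rho^*M-\ell E_0)$.
\item For $j\gg0$, the divisor $-(\rho^*A+jE_0)\sim\rho^*(j\pi^*L-A)$ is ample.
\item The divisor $m\Delta_Y$ is integral and supported on $E$. So the line bundle of $\pi^*L=-mK_Y-m\Delta_Y$ extends to the given lift of $(Y,E)$. This gives a lift of $(Y_C,E_C)$.
\end{enumerate}
Hence $\pi_C$ is a liftable resolution of $(C,\fu_C)$.

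\medskip
\textbf{The threshold.}
The usual computation for cones \cite[Proposition 3.14]{Kol13} gives
\[
K_{Y_C}+\Bigl(1-\frac1m\Bigr)E_0+\rho^*\Delta_Y=\pi_C^*(K_C+\Delta_C).
\]
So $(C,\Delta_C)$ is klt, and
\[
\lct(C,\Delta_C;\fu_C)=\min\Bigl\{\frac1{m\ell},\ \lct(X,\Delta;\fu)\Bigr\}.
\]
By Theorem \ref{thm:local} with $d=n+1$, the pair $(C,\Delta_C)$ is strongly $F$-regular. We conclude by Proposition \ref{prop:SS}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weak}]
Take $\Delta=0$, $m=1$, $a=-1$ and $b=0$, so that $\ell=(n+1)h-1$. Since $p\nmid h$, the space $V$ above contains a nonzero section of $\fn_X\otimes\cO_X(-\ell K_X)$. Hence $\lct(X;\fn_X)\geq\alpha(X)/\ell$, and Theorem \ref{thm:global} applies. Global $F$-regularity ascends along crepant birational morphisms to a Gorenstein variety \cite[Proposition 2.4]{KT24}.
\end{proof}

\subsection{Optimality of the bounds}

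We use Fedder's criterion \cite{Fed83}: the hypersurface $\{f=0\}$ is $F$-pure at the origin if and only if $f^{p-1}$ contains a monomial all of whose exponents are less than $p$.

\begin{example}\label{ex:double}
Fix an integer $j\geq1$, and let $p$ be a large prime of the form $p=2e(j+1)-1$. There are infinitely many such primes by Dirichlet's theorem. Put $d=e+\rdown{(e-2)/j}$ and
\[
X=\{w^2=x_1^{2e}+\dots+x_d^{2e}\}\subset\mathbb A^{d+1},\qquad\fn_X=(w,x_1^{2e-1},\dots,x_d^{2e-1}).
\]
This is the cone over a smooth double cover of $\P^{d-1}$. It is resolved by the total space of a line bundle, whose zero section $E_0$ has log discrepancy $d-e>0$. On this resolution $\ddiv(w)=eE_0+S$, with $E_0+S$ simple normal crossing. The ideal $\fn_X$ pulls back to $\cO(-eE_0-S)+\cO(-(2e-1)E_0)$, which becomes invertible after blowing up strata. The whole construction can be carried out over $W(k)$, so $(X,\fn_X)$ has a liftable resolution. The divisor $E_0$ gives an upper bound for the threshold and the element $w$ gives a lower bound, and they agree:
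\[
\lct(X;\fn_X)=\frac{d-e}{e}<1.
\]

A monomial of $f^{p-1}$ has the form $w^{2i_0}\prod_l x_l^{2ei_l}$ with $i_0+\dots+i_d=p-1$. If all its exponents are less than $p$, then $i_0\leq(p-1)/2$ and $i_l\leq j$ for $l\geq1$. This is impossible, because $dj\leq ej+e-2<(p-1)/2$. So $X$ is not $F$-pure.

As $p\to\infty$, we have $\lct(X;\fn_X)\to1/j$ and $p\cdot\lct(X;\fn_X)/d\to2$. Thus the constant $2$ in Theorem \ref{thm:local} cannot be lowered, even among singularities with small threshold. For $j=1$ the computation is valid whenever $e\geq3$, and it gives $2e=d+2$ and $p=2d+3$.
\end{example}

\begin{example}\label{ex:cubic}
Let $p\equiv2\pmod3$ and $X=\{x^3+y^3+z^3+t^{p+1}=0\}\subset\mathbb A^4$. The equation is Newton non-degenerate, and $\fn_X=(x^2,y^2,z^2,t^p)$ is a monomial ideal. So a toric modification of $\mathbb A^4$ gives a liftable resolution. An exceptional divisor with weights $(w_x,w_y,w_z,w_t)$ has log discrepancy
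\[
w_x+w_y+w_z+w_t-\min\{3w_x,3w_y,3w_z,(p+1)w_t\}\geq w_t>0.
\]
Hence $X$ is klt, $(X,\ddiv(t))$ is log canonical, and $\lct(X;\fn_X)\geq1/p$. On the other hand $X$ is not $F$-pure, because $(x^3+y^3+z^3)^{p-1}\in(x^p,y^p,z^p)$. So in dimension three, $F$-purity fails for arbitrarily large primes $p\geq1/\lct(X;\fn_X)$.
\end{example}

\begin{example}\label{ex:fermat}
Let $p\geq11$, and put $j=\rdown{\sqrt{p/2}}-1$ and $\delta=\rup{p/(j+1)}$. Then $2j+2\leq\delta<p$. The Fermat hypersurface $X\subset\P^\delta$ of degree $\delta$ is a smooth liftable Fano variety of dimension $n=\delta-1$, with $-K_X$ very ample. We have $\rdown{(p-1)/\delta}\leq j$, and $\delta(j+1)\leq p+j$ gives
\[
(\delta+1)j\leq p+2j-\delta<p-1.
\]
By Fedder's criterion, $X$ is not $F$-split. Here $p/n^2\to1/2$ as $p\to\infty$, whereas Theorem \ref{thm:global} applies for $p>2n(n+1)$.
\end{example}

\end{document}
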